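# Enochs' conjecture for cotorsion pairs: independence, and a ZFC proof in the set-generated case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Enochs conjectured that every covering class of modules is closed under direct limits. We show that for left classes of cotorsion pairs the conjecture is independent of ZFC, provided a proper class of measurable cardinals is consistent. For classes closed under products, it is equivalent to the existence of a proper class of measurable cardinals. For the classes $\operatorname{Add}(M)$ and $\operatorname{Filt}(\mathcal S)$ we prove it in ZFC.

## 1. Introduction

Let $\mathcal C$ be a class of modules closed under isomorphism. A map $f\colon P\to N$ with $P\in\mathcal C$ is a *precover* if every map from a member of $\mathcal C$ to $N$ lifts along $f$. It is a *cover* if moreover $fg=f$ forces $g\in\operatorname{End}P$ to be invertible. The class is *covering* if every module has a cover. Enochs proved that a precovering class closed under direct limits is covering, and asked whether every covering class is closed under direct limits [GT, §5.4].

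Write $\operatorname{Add}(M)$ for the summands of direct sums of copies of $M$. Write $\operatorname{Filt}(\mathcal S)$ for the transfinite extensions of modules from a set $\mathcal S$.

**Previous results.**

- Angeleri Hügel, Šaroch and Trlifaj [AST] proved the conjecture for the left class of a cotorsion pair whose right class is closed under direct limits.
- Šaroch [Sa] proved it for $\operatorname{Add}(M)$, and Bazzoni and Šaroch [BS] for $\operatorname{Filt}(\mathcal S)$, assuming suitable non-reflecting stationary sets; see also [CP]. In ZFC they need $M$ to be a direct sum of $\aleph_n$-generated modules, or $\mathcal S$ to consist of $\aleph_n$-presented modules, for a fixed $n<\omega$.
- Zhang [Zh] gave a counterexample assuming that there are no measurable cardinals. That class is not closed under extensions: it is a class of arrows containing all $0\to Y$ and all $X\to0$. So it leaves the case of cotorsion pairs open.

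**Theorem A.**

1. *If there is a proper class of measurable cardinals, then every covering class closed under pure extensions is closed under direct limits.*
2. *Assume $V=L$ and that there are no inaccessible cardinals. Let $E$ be an $\mathbb F_2$-vector space of dimension $\aleph_2$, and let $R=\operatorname{End}_{\mathbb F_2}E$. Then ${}^\perp E=\{N:\operatorname{Ext}^1_R(N,E)=0\}$ is covering but not closed under direct limits.*

The hypothesis of (2) holds in $L$, cut off at its first inaccessible if there is one. Hence **Enochs' conjecture for cotorsion pairs is independent of ZFC**, provided a proper class of measurable cardinals is consistent.

A submodule $\bigoplus_iN_i$ is a *local direct summand* if all its finite subsums are summands. A module $M$ has a *perfect decomposition* if local direct summands of modules in $\operatorname{Add}(M)$ are summands. In that case $\operatorname{Add}(M)$ is closed under direct limits [AS, Theorem 1.4].

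**Theorem B (ZFC).**

1. *If $\operatorname{Filt}(\mathcal S)$ is covering, then it is closed under direct limits.*
2. *If every direct limit of modules in $\operatorname{Add}(M)$ has an $\operatorname{Add}(M)$-cover, then $M$ has a perfect decomposition.*

Part (1) applies to every cotorsion pair generated by a set [GT, Theorem 7.13]. Part (2) answers Šaroch's question whether [Sa, Theorem 2.2] holds in ZFC. Combined with the ZFC implications in [Sa, Corollary 2.3], it shows that $M$ has a perfect decomposition if and only if all the rings $\operatorname{End}(M^{(\kappa)})$ are semiregular.

**Theorem C.** *The following are equivalent.*

1. *Over every ring, every covering class closed under products is closed under direct limits.*
2. *There is a proper class of measurable cardinals.*

We do not decide whether the conjecture for completely arbitrary classes is consistent.

**Related ideas.** The conjecture can be restated using Christensen and Thompson's distinction between *minimal* complexes and *pure-minimal* ones, which have no nonzero pure-acyclic pure subcomplex [CT]. Let $N$ be a direct limit of modules in $\mathcal C$, and let $P\to N$ be its cover, with kernel $K$. The complex $K\to P$ is minimal, and $K\xrightarrow{=}K$ is a pure-acyclic pure subcomplex. So Enochs' conjecture says exactly that these minimal complexes are pure-minimal.

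In [CT] the two notions are shown to agree when the pure subobjects split, and pure-minimality is used to characterize perfect rings. We obtain the required splitting from the minimality of the cover of a much larger module. In the other direction, [CT] shows that $\mathbb Z_{(p)}\to\widehat{\mathbb Z}_p$ is minimal but not pure-minimal, because there are no maps back. Our counterexample arranges a similar shortage of maps for all modules at once.

The use of a full endomorphism ring and of universal extensions in §5 follows Zhang [Zh]. The new ingredient there is the vanishing of $\operatorname{Ext}^1_R(E^I,E)$, proved in §6.

## 2. Covers and chains of summands

Covering classes are closed under direct sums and summands. Let $f\colon P\to N$ be a $\mathcal C$-cover with kernel $K$. We use two standard consequences of minimality. The second is Wakamatsu's argument.

**(C1)** *If $r\colon Y\to P$ has image in $K$ and $h\colon P\to Y$ is any map, then $hr$ lies in the Jacobson radical of $\operatorname{End}Y$.*

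Indeed, $f(1-rh)=f$, so $1-rh$ is invertible, and hence so is $1-hr$. The same holds with $gh$ in place of $h$, for any $g\in\operatorname{End}Y$.

**(C2)** *Let $X\subseteq B$ and $v\colon X\to K$. If the pushout $Q$ of $P\leftarrow X\to B$ lies in $\mathcal C$, then $v$ extends to a map $B\to K$.*

Indeed, the map $Q\to N$ that is $f$ on $P$ and $0$ on $B$ lifts to $q\colon Q\to P$. As $q|_P$ is an automorphism over $N$, we may assume $q|_P=1$. Then $q|_B$ is the extension.

A *split chain* in $A$ is a continuous chain of submodules $(X_\alpha)_{\alpha\le\lambda}$, with $\lambda$ an infinite cardinal, such that $X_0=0$ and each $X_{\alpha+1}$ is a summand of $A$. We put $X=X_\lambda$.

**Lemma 2.1.** *Let $\mathcal C$ be covering but not closed under direct limits. Then some $A\in\mathcal C$ has a split chain with the following properties.*

(a) *$A/X_\alpha\in\mathcal C$ for all $\alpha<\lambda$.*

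(b) *If $\alpha<\lambda$, $\pi\colon W\to M$ is a cover and $g\colon A\to M$ is a map, then every lift of $g|_{X_\alpha}$ to $W$ extends to a lift of $g$.*

(c) *Let $P\to A/X$ be the cover, with kernel $K$, and let $a\colon A\to P$ lift the projection. Then $v=a|_X\colon X\to K$ does not extend to a map $A\to K$.*

*Proof.* Closure under colimits of well-ordered chains implies closure under direct limits [AR, 1.6–1.7]. Take a chain $(A_\alpha)_{\alpha<\lambda}$ in $\mathcal C$ of least length whose colimit is not in $\mathcal C$. Then $\lambda$ is an infinite regular cardinal.

Put $A=\bigoplus A_\alpha$. Let $X_{\alpha+1}$ be the kernel of the split epimorphism $\bigoplus_{\beta\le\alpha}A_\beta\to A_\alpha$, and take unions at limits. Then $A/X$ is the colimit of the chain. Property (a) is clear for non-limit $\alpha$, and follows at limits from the minimality of $\lambda$.

For (b), it suffices to extend every map $X_\alpha\to\ker\pi$ to $A$. The pushout of $W\leftarrow X_\alpha\to A$ is isomorphic to $W\oplus A/X_\alpha$ for non-limit $\alpha$. For limit $\alpha$ it is the colimit of a chain of such modules of length $\alpha$. So (C2) applies.

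If $v$ extended to $v'\colon A\to K$, then $a-v'$ would induce a section of $P\to A/X$, giving $A/X\in\mathcal C$. This proves (c). ∎

## 3. Proof of Theorem B

**Proposition 3.1.** *Let $\mathcal C$ be closed under finite direct sums, and suppose that all direct limits of modules in $\mathcal C$ have covers. Let $\mathcal K$ be a class containing the kernels of all covers. Suppose there is an infinite cardinal $\kappa$ such that each $W\in\mathcal C$ has a family $\mathcal H$ of submodules satisfying:*

(H1) *$0\in\mathcal H$, and $\mathcal H$ is closed under unions of chains.*

(H2) *For $H\in\mathcal H$ and $S\subseteq W$, some $H'\in\mathcal H$ contains $H\cup S$ and has $|H'|\le|H|+|S|+\kappa$.*

(H3) *Every map from a member of $\mathcal H$ to a member of $\mathcal K$ extends to $W$.*

*If $A\in\mathcal C$ has a split chain satisfying* (a) *and* (b), *then every map from $X$ to a member of $\mathcal K$ extends to $A$.*

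*Proof.* Put $\rho=\kappa+\lambda+|A|$ and $J=(2^\rho)^+$. Let $r_\alpha\colon A\to A/X_\alpha$ be the projection. For $S\subseteq\lambda\times J$, let
$$g_S\colon A\longrightarrow\prod_{(\alpha,j)\in\lambda\times J}A/X_\alpha$$
have coordinate $r_\alpha$ at $(\alpha,j)\in S$, and $0$ elsewhere.

Put $T=\sum_Sg_S(A)$. This is the directed union of the modules $\bigoplus_{S\in\mathcal P}g_S(A)$, over the finite partitions $\mathcal P$ of $\lambda\times J$. Each summand is isomorphic to some $A/X_\alpha$. Hence $T$ has a cover $\pi\colon W\to T$.

Let $p_{\alpha,j}\colon W\to A/X_\alpha$ be the coordinates of $\pi$. Let $y_{\alpha,j}\colon A/X_\alpha\to W$ lift the coordinate inclusions. Fix the family $\mathcal H$ for $W$.

We recursively construct indices $j_\alpha\in J$, a map $y\colon X\to W$, and a continuous chain $(H_\alpha)_{\alpha\le\lambda}$ in $\mathcal H$. Writing $g^\alpha=g_{\{(\beta,j_\beta):\beta<\alpha\}}$, we require
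$$|H_\alpha|\le\rho,\qquad y(X_\alpha)\subseteq H_\alpha,\qquad \pi y=g^\alpha\text{ on }X_\alpha .$$
Start with $H_0=0$ and take unions at limits. This is legitimate because $g^\beta=g^\alpha$ on $X_\alpha$ for $\beta\ge\alpha$.

At step $\alpha$, use (b) to extend $y|_{X_\alpha}$ to a lift $y'\colon A\to W$ of $g^\alpha$. There are at most $2^\rho$ maps $H_\alpha\to A/X_\alpha$. So there are distinct $j_\alpha,j'\in J$ such that $d_\alpha=p_{\alpha,j_\alpha}-p_{\alpha,j'}$ vanishes on $H_\alpha$. Define
$$y=y'+y_{\alpha,j_\alpha}r_\alpha\quad\text{on }X_{\alpha+1},$$
and choose $H_{\alpha+1}$ by (H2). The requirements are preserved. Since $d_\alpha y'=0$, we also have
$$d_\alpha(H_\alpha)=0,\qquad d_\alpha y=r_\alpha\text{ on }X_{\alpha+1}.\tag{1}$$

*Claim: every map $v\colon X\to K$ with $K\in\mathcal K$ equals $sy$ for some $s\colon W\to K$.*

We define $s$ on $H_\alpha$ recursively so that $sy=v$ on $X_\alpha$. Extend $s|_{H_\alpha}$ to $s'\colon W\to K$ by (H3). The restriction of $v-s'y$ to the summand $X_{\alpha+1}$ extends to $A$ and vanishes on $X_\alpha$. So it agrees on $X_{\alpha+1}$ with $tr_\alpha$, for some $t\colon A/X_\alpha\to K$. By (1), we can take $s=s'+td_\alpha$ on $H_{\alpha+1}$. Take unions at limits, and finally extend from $H_\lambda$ to $W$. This proves the claim.

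Now lift $g^\lambda$ to $\tilde g\colon A\to W$. The map $y-\tilde g|_X$ has image in $\ker\pi$. By the claim it equals $sy$ for some $s\colon W\to\ker\pi$. Since $\pi$ is a cover, $1-s$ is invertible, and
$$y=(1-s)^{-1}\tilde g|_X .$$
Thus $y$ extends to $A$. By the claim, so does every map $X\to K\in\mathcal K$. ∎

*Proof of Theorem B(1).* The Hill lemma [GT, Theorem 7.10] provides a cardinal $\kappa$ and, for each $W\in\operatorname{Filt}(\mathcal S)$, a family $\mathcal H$ of submodules such that:

- $\mathcal H$ contains $0$ and is closed under arbitrary sums;
- each element of $W$ lies in a member of size at most $\kappa$;
- $W/H\in\operatorname{Filt}(\mathcal S)$ for all $H\in\mathcal H$.

This gives (H1) and (H2). Since $\operatorname{Filt}(\mathcal S)$ is closed under extensions, (C2) gives (H3) for the class of kernels of covers. Proposition 3.1 now rules out the situation of Lemma 2.1. ∎

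*Proof of Theorem B(2).* By the Kaplansky–Walker theorem [AF, 26.1], each $W\in\operatorname{Add}(M)$ is a direct sum of modules of size at most $\kappa=|M|+|R|+\aleph_0$. Its partial sums satisfy (H1)–(H3), with $\mathcal K$ the class of all modules.

Let $X=\bigoplus_{\beta<\lambda}N_\beta$ be a local direct summand of $A\in\operatorname{Add}(M)$, where $\lambda$ is an infinite cardinal. By induction on $\lambda$, each $X_\alpha=\bigoplus_{\beta<\alpha}N_\beta$ with $\alpha<\lambda$ is a summand. So (a) and (b) hold. By Proposition 3.1, the identity of $X$ extends to a map $A\to X$. ∎

## 4. Measurable cardinals

In this section $\mathcal C$ is a covering class.

**Lemma 4.1.** *Let $f\colon P\to N$ be a cover with kernel $K$, and let $u\colon Y\to K$ be a cover. Let $\mu>|P|+|Y|$ be measurable, and put $J=\mu^+$. Suppose $W\in\mathcal C$ has maps $y_j\colon Y\to W$ and $p_j\colon W\to Y$, for $j\in J$, with $p_iy_j=\delta_{ij}$. Then there is $\sigma\colon W\to Y$ with $\sigma y_j=1$ for $\mu^+$ many $j$.*

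*Proof.* Form $M$ from $W\oplus P^{(J)}$ by identifying $y_jx$ with $ux$ in the $j$-th copy of $P$, for all $x\in Y$ and $j\in J$. The canonical maps $w\colon W\to M$ and $\iota_j\colon P\to M$ satisfy $wy_j=\iota_ju$.

Let $\pi\colon Q\to M$ be a cover, and choose lifts $\tilde w$ and $\tilde\iota_j$. The map $\tilde wy_j-\tilde\iota_ju$ has image in $\ker\pi$, and $u$ has image in $\ker f$. Applying (C1) to both covers gives
$$1+h\tilde wy_j\ \text{ is invertible for every }h\colon Q\to Y.\tag{2}$$

As $\mu$ is regular, there are sets $D_j\subseteq\mu$ ($j\in J$) of size $\mu$ whose pairwise intersections have size less than $\mu$. Choose a nonprincipal $\mu$-complete ultrafilter $U_j$ on $\mu$ containing $D_j$. Then $D_i\notin U_j$ for $i\ne j$.

For $\alpha<\mu$, define $\varphi_\alpha\colon M\to N$ by
$$\varphi_\alpha w=0,\qquad \varphi_\alpha\iota_j=\begin{cases}f&\alpha\in D_j,\\0&\alpha\notin D_j.\end{cases}$$
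Lift $\varphi_\alpha\pi$ to $q_\alpha\colon Q\to P$. Since $|P|<\mu$, the pointwise limit $q^j=\lim_{U_j}q_\alpha$ exists and is a homomorphism.

Define $\ell_j\colon M\to P$ by $\ell_jw=up_j$ and $\ell_j\iota_i=\delta_{ij}$. Each element of $M$ involves only finitely many copies of $P$, so $\lim_{U_j}\varphi_\alpha=f\ell_j$. Therefore $q^j-\ell_j\pi$ maps $Q$ into $K$, and so equals $uh_j$ for some $h_j\colon Q\to Y$. It follows that
$$q^j\tilde wy_j=u\theta_j,\qquad\text{where }\theta_j=1+h_j\tilde wy_j .$$
By (2), $\theta_j$ is invertible.

Since $|Y|<\mu$, there is $\alpha(j)<\mu$ with $q_{\alpha(j)}\tilde wy_j=u\theta_j$. One value $\alpha$ occurs as $\alpha(j)$ for $\mu^+$ many $j$. The map $q_\alpha\tilde w$ has image in $K$, so it equals $us$ for some $s\colon W\to Y$.

For these $j$ we have $usy_j\theta_j^{-1}=u$. As $u$ is a cover, $sy_j$ is invertible. Since $|\operatorname{End}Y|<\mu$, a single automorphism $\theta$ occurs as $sy_j$ for $\mu^+$ many $j$. Take $\sigma=\theta^{-1}s$. ∎

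*Proof of Theorem A(1) and of* (2)⇒(1) *in Theorem C.* Suppose that $\mathcal C$ is not closed under direct limits, and take $A,X_\alpha,P,K,a,v$ from Lemma 2.1. Let $u\colon Y\to K$ be a cover.

First, $v=ut$ for some $t\colon X\to Y$. Indeed, given $t$ on $X_\alpha$, extend $v|_{X_{\alpha+1}}$ to $A$, apply (b) to $u$, and restrict to $X_{\alpha+1}$. Take unions at limits.

Choose a measurable $\mu>|P|+|Y|+\lambda$ and put $J=\mu^+$. Let $\pi\colon W\to Y^J$ be a cover, with kernel $K'$. Let $y_j\colon Y\to W$ lift the coordinate inclusions. By Lemma 4.1, after renaming indices, there is $\sigma\colon W\to Y$ with $\sigma y_\alpha=1$ for all $\alpha<\lambda$.

We recursively construct maps $g_\alpha\colon A\to Y$ vanishing on $X_\alpha$, and a map $y\colon X\to W$. Let $g^\alpha\colon A\to Y^J$ have coordinate $g_\beta$ at $\beta<\alpha$, and $0$ elsewhere. We require
$$\pi y=g^\alpha\quad\text{and}\quad\sigma y=t\qquad\text{on }X_\alpha .$$
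At step $\alpha$, use (b) to extend $y|_{X_\alpha}$ to a lift $y'\colon A\to W$ of $g^\alpha$. Extend $t|_{X_{\alpha+1}}$ to $t'\colon A\to Y$. Put $g_\alpha=t'-\sigma y'$, and put $y=y'+y_\alpha g_\alpha$ on $X_{\alpha+1}$. The requirements are preserved, and they pass to unions at limits.

Lift $g^\lambda$ to $\tilde g\colon A\to W$. Then $e=y-\tilde g|_X$ maps $X$ into $K'$, and
$$v=u\sigma\tilde g|_X+u\sigma e.\tag{3}$$

If $\mathcal C$ is closed under products, then $K'=0$. So $v$ extends to $A$, contradicting (c).

Suppose instead that $\mathcal C$ is closed under pure extensions. Since $X$ is pure in $A$, the sequence
$$0\to X\xrightarrow{(1,-v)}A\oplus K\xrightarrow{(a,1)}P\to0$$
is pure exact. Its pushout along $e\colon X\to W$ is a pure extension of $P$ by $W$, and so lies in $\mathcal C$. By (C2), there are $b\colon A\to K'$ and $c\colon K\to K'$ with $e=b|_X+cv$. Then (3) becomes
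$$(1-u\sigma c)\,v=u\sigma(\tilde g+b)|_X .$$
By (C1) for $\pi$, the endomorphism $1-u\sigma c$ of $K$ is invertible. Again $v$ extends to $A$, a contradiction. ∎

## 5. The counterexamples

Let $k=\mathbb F_2$, and let $\theta$ be an infinite cardinal with $\theta^{\aleph_0}=\theta$. Put $E=k^{(\theta)}$ and $R=\operatorname{End}_kE$. Then $R\cong E^\theta$ as left $R$-modules.

Write $k[I]$ for the vector space with basis $I$. It embeds in $\operatorname{Hom}_R(E^I,E)$ as the span of the projections. For a partition $Z$ of $I$, let $E^Z\subseteq E^I$ consist of the functions that are constant on each piece. We write $Z'\ge Z$ if $Z'$ refines $Z$, and $\vee$ for common refinement. The induced map $k[Z']\to k[Z]$ is written $m\mapsto m|Z$.

We use the following observation.

**(S)** *For an inverse system of sets $Z$ over a countably directed poset, $\varprojlim k[Z]=k[\varprojlim Z]$.*

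Indeed, the support sizes in a compatible family are nondecreasing, hence bounded. Once they are maximal, the supports map bijectively to each other.

The next lemma is a Łoś-type theorem. For countable dimension, see [Zh].

**Lemma 5.1.** *If no measurable cardinal exceeds $\theta$, then $\operatorname{Hom}_R(E^I,E)=k[I]$ for every set $I$.*

*Proof.* If $|I|\le\theta$, then $E^I$ is a summand of $R$, and the assertion follows from $\operatorname{Hom}_R(R,E)=E$. In general, $E^I$ is the countably directed union of the $E^Z$ with $|Z|\le\theta$. By (S), $\operatorname{Hom}_R(E^I,E)=k[\varprojlim Z]$. A point of $\varprojlim Z$ is a $\theta^+$-complete ultrafilter on $I$, and by hypothesis it is principal. ∎

*Proof of* (1)⇒(2) *in Theorem C.* This is a variant of Zhang's example. Suppose the measurable cardinals are bounded, and take $\theta$ above them. The $R$-linear maps $d\colon A\to B$ form the module category of a triangular matrix ring. Let $\mathcal D$ consist of those $d$ through which every map $A\to E$ factors.

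*The class $\mathcal D$ is covering.* Given $d$, choose maps $u_i\colon A\to E$ ($i\in I$) forming a basis of $\operatorname{Hom}(A,E)$ modulo $\operatorname{Hom}(B,E)d$. Then $(d,u)\colon A\to B\oplus E^I$ lies in $\mathcal D$. Its projection to $d$ is a precover: given $d'\in\mathcal D$ and $(a,b)\colon d'\to d$, factor $ua$ through $d'$.

An endomorphism over $d$ is the identity on $A$, and has the form $(b,x)\mapsto(b,sb+tx)$ with $sd+tu=u$. Lemma 5.1 and the independence of the $u_i$ give $t=1$. So the endomorphism is invertible.

*It is closed under products.* Let $\varphi\colon\prod_{i\in I}A_i\to E$, and let $a=(a_i)$ be an element of the product. Apply Lemma 5.1 to the map $R^I\to E$ given by $(r_i)\mapsto\varphi((r_ia_i)_i)$. It shows that $\varphi(a)=\sum\varphi(a_i)$, with finitely many nonzero terms. As this holds for every $a$, the map $\varphi$ factors through a finite subproduct. The assertion follows.

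*It is not closed under direct limits.* The split maps $E^n\to E^\omega$ lie in $\mathcal D$. Their colimit $E^{(\omega)}\to E^\omega$ does not, because summation does not extend to $E^\omega$, by Lemma 5.1. ∎

**Theorem 5.2.** *Assume $V=L$ and that there are no inaccessible cardinals. For $\theta=\aleph_2$, we have $\operatorname{Ext}^1_R(E^I,E)=0$ for every set $I$.*

*Proof of Theorem A(2), given Theorem 5.2.* Let $N$ be a module, and let $I$ be a $k$-basis of $\operatorname{Ext}^1(N,E)$. Since $\operatorname{Ext}^1(N,E^I)=\operatorname{Ext}^1(N,E)^I$, this basis defines an extension
$$0\to E^I\to P\to N\to0 .$$
By Lemma 5.1, the connecting map $\operatorname{Hom}(E^I,E)\to\operatorname{Ext}^1(N,E)$ is bijective.

Its surjectivity and Theorem 5.2 give $P\in{}^\perp E$. The map $P\to N$ is then a precover, since $\operatorname{Ext}^1(-,E^I)$ vanishes on ${}^\perp E$. Injectivity of the connecting map shows that every $h\colon P\to E^I$ vanishes on $E^I$. Hence $h^2=0$, and $1+h$ is invertible. So $P\to N$ is a cover.

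Finally, $E^\omega/E^{(\omega)}$ is the colimit of the projective modules $E^\omega/E^n$, while
$$\operatorname{Ext}^1(E^\omega/E^{(\omega)},E)\cong k^\omega/k^{(\omega)}\ne0.\qquad∎$$

## 6. Proof of Theorem 5.2

We use GCH and two further consequences of $V=L$.

**(K)** For infinite regular $\nu$ there are $\nu^{++}$ functions $\nu^+\to\nu$, any two of which agree at no more than $\nu$ points. These come from the branches of a $\nu^+$-Kurepa tree [De, Chapter IV].

**(D)** Every uniform ultrafilter is regular (Donder [Do]). A regular ultrafilter $U$ on $\kappa$ has $|\omega^\kappa/U|=2^\kappa$ [CK, 4.3.7]. Restricting an ultrafilter to a member of least size and using GCH, we obtain the form we need: if $\tau$ is infinite and $|\omega^I/U|\le2^\tau$, then $U$ contains a set of size at most $\tau$.

### Two lemmas

**Lemma 6.1.** *Let $(T_\alpha)_{\alpha<\tau}$ be an inverse system of sets, with $\tau$ a limit ordinal. Let $c(\alpha,\beta)\in k[T_\alpha]$ satisfy*
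$$c(\alpha,\gamma)=c(\alpha,\beta)+c(\beta,\gamma)|T_\alpha\qquad(\alpha<\beta<\gamma).$$
*Suppose the support sizes of the $c(\alpha,\beta)$ are bounded for $\alpha<\beta$ in a cofinal set $D$. Then there are $b_\alpha\in k[T_\alpha]$ with $c(\alpha,\beta)=b_\alpha-b_\beta|T_\alpha$ on a final segment of $D$.*

*Proof.* Let $T_\alpha^*\supseteq T_\alpha$ be the ultrapower by an ultrafilter on $D$ containing all final segments. For $\alpha\in D$, the function $\gamma\mapsto c(\alpha,\gamma)$ defines an element $e_\alpha\in k[T_\alpha^*]$. These elements have bounded support size, and $e_\alpha=c(\alpha,\beta)+e_\beta|T_\alpha^*$.

Write $e_\alpha=b_\alpha+e'_\alpha$, with $b_\alpha$ supported in $T_\alpha$ and $e'_\alpha$ supported outside it. Then $e'_\alpha$ is the part of $e'_\beta|T^*_\alpha$ outside $T_\alpha$. So the support size of $e'_\alpha$ is nondecreasing, and hence eventually constant. From then on $e'_\beta|T_\alpha^*=e'_\alpha$, which gives the assertion. ∎

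**Lemma 6.2.** *Let $\tau$ be an infinite cardinal, and let $\Omega$ be a set of size at most $\tau$ with an ideal of null sets, possibly improper. Let $\mathcal Z$ consist of the partitions of $I$ with at most $\tau^{++}$ pieces. Suppose functions $m_Z\colon\Omega\to k[Z]$, for $Z\in\mathcal Z$, satisfy $m_{Z'}|Z=m_Z$ almost everywhere (a.e.) whenever $Z'\ge Z$.*

*Then there is $X\subseteq I$ of size at most $\tau^{++}$ with the following property: whenever $X$ is a union of pieces of $Z\in\mathcal Z$, the function $m_Z$ is a.e. supported on pieces inside $X$.*

*Proof.* There are at most $\tau^+$ functions of the form $|\operatorname{supp}m_Z|\colon\Omega\to\omega$. Choose one $Z$ for each, and let $Z_1$ be their common refinement. By GCH, $Z_1\in\mathcal Z$. For $Z\ge Z_1$ the support sizes of $m_Z$ and $m_{Z_1}$ agree a.e. So a.e. the first support maps bijectively onto the second.

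Put $\Omega'=\{(w,z):w\in\Omega,\ z\in\operatorname{supp}m_{Z_1}(w)\}$. Call a subset of $\Omega'$ null if its projection to $\Omega$ is null. The inverse bijections give maps $p_Z\colon\Omega'\to Z$ for $Z\ge Z_1$, defined and compatible a.e.

Let $\mathcal V$ be an ultrafilter on $\Omega'$ containing no null set. It determines an ultrafilter $U$ on $I$: a set $S$ lies in $U$ if $p_Z\subseteq S$ holds $\mathcal V$-a.e. for all sufficiently fine $Z$. The assignment $g\mapsto g\circ p_Z$, with $Z$ sufficiently fine, embeds $\omega^I/U$ in $\omega^{\Omega'}/\mathcal V$. By (D), $U$ contains a set $X_{\mathcal V}$ of size at most $\tau$.

Let $X$ be the union of these sets, of which there are at most $\tau^{++}$. Suppose $Z\ge Z_1$ and $X$ is a union of pieces of $Z$. The set where $p_Z\not\subseteq X$ lies in no $\mathcal V$, so it is null. For general $Z$, apply this to $Z\vee Z_1$. ∎

### The induction

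We argue by induction on $\kappa=|I|$. For $\kappa\le\aleph_2$ the module $E^I$ is projective. So let $\kappa>\aleph_2$, and fix an extension of $E^I$ by $E$. A *section over* a submodule $F\subseteq E^I$ is a lift of the inclusion of $F$ to the middle term. We need a section over $E^I$.

Call a subset or a partition of $I$ *small* if it has size less than $\kappa$. The induction hypothesis and Lemma 5.1 give the following.

- For a small partition $Z$, sections over $E^Z$ exist, and they form a coset of $k[Z]$. They extend to every finer small partition, since $k[Z']\to k[Z]$ is onto.
- For a small subset $X$, there is a section over $E^X$, the module of functions supported in $X$.

As there are no inaccessibles, $\kappa$ is singular or a successor.

### The singular case

Put $\tau=\operatorname{cf}\kappa$. Partition $I$ into small sets $I_\alpha$ ($\alpha<\tau$), and choose sections $s_\alpha$ over $E^{I_\alpha}$.

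For $Z\in\mathcal Z$ as in Lemma 6.2, choose a section $a_Z$ over $E^{Z\vee\{I_\alpha\}_\alpha}$. Let $m_Z(\alpha)\in k[Z]$ be the functional
$$\varphi\longmapsto(a_Z-s_\alpha)(1_{I_\alpha}\varphi)\qquad(\varphi\in E^Z).$$
Changing $a_Z$ changes only finitely many of the $m_Z(\alpha)$. So Lemma 6.2 applies with the ideal of finite subsets of $\tau$, and it gives a small set $X$.

Let $Z\in\mathcal Z$ refine both $\{I_\alpha\}_\alpha$ and $\{X,I\setminus X\}$. Only finitely many $m_Z(\alpha)$ have a nonzero part outside $X$. Subtract these parts from $a_Z$. This gives a section over $E^Z\cap E^{I\setminus X}$ that agrees with every $s_\alpha$ where both are defined.

Such a section is unique, because two of them differ by a finitely supported functional that vanishes on each $I_\alpha$. So these sections glue to a section over $E^{I\setminus X}$. Together with a section over $E^X$, this splits the extension.

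### The successor case

Let $\kappa=\nu^+$ with $\nu\ge\aleph_2$, so that small means of size at most $\nu$. Identify $I$ with $\{0,1\}^\nu$. Put $\tau=\operatorname{cf}\nu$, and choose a strictly increasing sequence $(\nu_\alpha)_{\alpha<\tau}$ cofinal in $\nu$, with $\nu_0=0$.

Let $Y_\alpha$ be the partition of $I$ by restriction to $\nu_\alpha$. Call the pieces of these partitions *balls*. There are at most $\nu$ balls, and we give $I$ the topology they generate. For a small partition $Z$, put
$$F_Z=\bigcup_{\alpha<\tau}E^{Y_\alpha\vee Z}.$$
Then $E^I$ is the directed union of the $F_Z$. We first find sections over each $F_Z$, and then choose them compatibly.

#### Step 1. For every small partition $Z_0$ there is a section over $F_{Z_0}$.

If $\tau=\omega$, extend sections one level at a time. So let $\tau>\omega$.

Put $T_\alpha=Y_\alpha\vee Z_0$, and choose sections $a_\alpha$ over $E^{T_\alpha}$. Let $c(\alpha,\beta)\in k[T_\alpha]$ be the restriction of $a_\beta-a_\alpha$ to $E^{T_\alpha}$. It suffices to bound the support sizes of $c$ on a cofinal set, because Lemma 6.1 then makes the sections $a_\alpha+b_\alpha$ compatible.

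Put
$$\Omega=\{(\alpha,\beta,t):\alpha<\beta<\tau,\ t\in\operatorname{supp}c(\alpha,\beta)\}.$$
Call $N\subseteq\Omega$ *null* if there are finite sets $B_\alpha\subseteq T_\alpha$ such that, for all $(\alpha,\beta,t)\in N$, the piece $t$ contains a member of $B_\alpha\cup B_\beta$. The null sets form an ideal.

For a small partition $Z$, extend each $a_\alpha$ to a section $a^Z_\alpha$ over $E^{T_\alpha\vee Z}$. Let $m_Z(\alpha,\beta,t)\in k[Z]$ be the functional
$$\varphi\longmapsto(a^Z_\beta-a^Z_\alpha)(1_t\varphi)\qquad(\varphi\in E^Z).$$
These functions have three properties.

(i) The function $m_Z$ is nowhere zero on $\Omega$. To see this, evaluate on constant functions.

(ii) We have $m_{Z'}|Z=m_Z$ a.e. for $Z'\ge Z$. Indeed, two choices of $a^Z_\alpha$ differ by a finitely supported functional, so changing the choices affects $m_Z$ only on a null set.

(iii) If a small set $X$ is a union of pieces of $Z$, then $m_Z$ is a.e. supported outside $X$. Indeed, on $E^X\cap E^{T_\alpha\vee Z}$, each $a_\alpha^Z$ differs from one fixed section over $E^X$ by a finitely supported functional.

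*Suppose $\nu$ is singular.* Then $\tau^{++}<\nu$. Lemma 6.2, together with (i)–(iii), shows that $\Omega$ itself is null. The witnessing sets $B_\alpha$ have a constant size $n$ on a cofinal set. On that set $|\operatorname{supp}c(\alpha,\beta)|\le2n$.

*Suppose $\nu$ is regular,* so that $\tau=\nu$. For $g\colon I\to\nu$, let $m_g\colon\Omega\to k[\nu]$ be the image under $g$ of $m_Z$, where $Z$ is the partition into fibres of $g$. There are at most $\nu^+$ possibilities for $m_g$. By (K), there are functions $g_i$ ($i<\omega_1$) with the same $m_{g_i}=m$, such that the set $X$ of points where some two of them agree is small.

Let $Z$ be the common refinement of their fibre partitions and $\{X,I\setminus X\}$. It is small because $\nu^{\aleph_1}=\nu$. By (ii) and (iii), there are null sets $N_i$ outside which $m_Z$ is supported off $X$ and has image $m$ under $g_i$.

We claim that each $w\in\Omega$ lies in all but finitely many $N_i$. Fix $\gamma\in\operatorname{supp}m(w)$, using (i). If $w\notin N_i$, then $g_i$ takes the value $\gamma$ on some piece of the finite set $\operatorname{supp}m_Z(w)$, and this piece is disjoint from $X$. No such piece can serve for two indices $i$. This proves the claim.

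Let $(B^i_\alpha)_\alpha$ witness that $N_i$ is null. For each $\alpha$, choose $n<\omega$ and a countably infinite set $S\subseteq\omega_1$ with $|B^i_\alpha|\le n$ for all $i\in S$. There are only $\aleph_1<\tau$ pairs $(n,S)$, so one pair works on a cofinal set.

For $\alpha<\beta$ in that set, the finitely many triples $(\alpha,\beta,t)\in\Omega$ all lie in a single $N_i$ with $i\in S$. Hence $|\operatorname{supp}c(\alpha,\beta)|\le2n$. This completes Step 1.

#### Step 2. Good sections.

Let $\Gamma$ consist of the closures of the nonempty subsets of $I$ of size at most $\aleph_1$. Any $\aleph_1$ members of $\Gamma$ lie in a single member. Each member has size at most $\aleph_2$. Indeed, if $\tau>\aleph_1$ then sets of size $\aleph_1$ are already closed, and otherwise each point of the closure is the limit of a $\tau$-sequence from the set.

For $C\in\Gamma$, let $\mathcal B(C)$ be the set of balls $t$ such that every strictly larger ball meets $C$. The balls in $\mathcal B(C)$ that miss $C$ are the *exits* of $C$. They partition $I\setminus C$.

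The exits and the singletons of $C$ form a small partition $P_C$. Every ball in $\mathcal B(C)$ is a union of its pieces. If $C\subseteq C'$, then $\mathcal B(C)\subseteq\mathcal B(C')$ and $P_C\le P_{C'}$.

Fix a small partition $Z$, and put
$$M_Z=\operatorname{Hom}(F_Z,E)=\varprojlim_\alpha k[Y_\alpha\vee Z].$$
The space $k[I]$ embeds in $M_Z$. For $m\in M_Z$ and a ball $t$, let $m(t)\in k[Z]$ be the functional $\varphi\mapsto m(1_t\varphi)$. The elements of $M_Z$ correspond exactly to the families $(m(t))_t$ such that:

- $m(t)$ is supported on pieces meeting $t$;
- at each level, only finitely many $m(t)$ are nonzero;
- $m(t)$ is the sum of the values on the sub-balls of $t$ at any later level.

Write $m\sim_Cm'$ if $m-m'$ agrees on $\mathcal B(C)$ with an element of $k[I]$.

Two sections over $F_{Z\vee P_C}$ differ on $E^{Z\vee P_C}$ by an element of $k[I]$. So their difference, restricted to $F_Z$, is $\sim_C0$. Call a section $a$ over $F_Z$ *good* if
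$$a-b|_{F_Z}\sim_C0$$
for every $C\in\Gamma$ and for one, equivalently every, section $b$ over $F_{Z\vee P_C}$. For $Z'\ge Z$, a good section over $F_{Z'}$ restricts to a good section over $F_Z$.

We need the following uniqueness statement.

**(U)** *If $m\sim_C0$ and $m$ vanishes on all balls missing $C$, then $m\in k[I]$.*

To prove it, let $p\in k[I]$ agree with $m$ on $\mathcal B(C)$. The part of $p$ outside $C$ vanishes on every exit, hence on every ball meeting $C$. So $m$ equals the part of $p$ inside $C$.

Every $m\in M_Z$ vanishes on all balls missing a suitable $C\in\Gamma$. For $\tau=\omega$ this holds because $m$ is nonzero on only countably many balls. For $\tau>\omega$ it follows from (S). Hence, by (U), the good sections over $F_Z$ form a coset of $k[I]$, provided that one exists.

#### Step 3. Good sections exist.

By Step 1, choose a section $a$ over $F_Z$ and sections $b_C$ over $F_{Z\vee P_C}$. Put $m_C=b_C|_{F_Z}-a$. Then $m_C\sim_Cm_{C'}$ whenever $C\subseteq C'$. It suffices to find $m\in M_Z$ with $m\sim_Cm_C$ for all $C\in\Gamma$, since $a+m$ is then good.

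*Suppose $\tau>\omega$.* By (S), $M_Z$ has a basis consisting of the pairs $(x,z)$ with $z\in Z$ and $x$ in the closure of $z$. The pairs with $x\in z$ span $k[I]$. Call the other pairs *extra*.

If $x\notin C$, then $(x,z)$ agrees on $\mathcal B(C)$ with any point of $z$ in the exit containing $x$. If $x\in C$, then the small balls around $x$ detect the coefficient of $(x,z)$. So $m\sim_Cm'$ holds exactly when $m$ and $m'$ have the same coefficients at all extra pairs with $x\in C$.

In particular, the coefficient of an extra pair $(x,z)$ in $m_C$ does not depend on the choice of $C\ni x$. Only finitely many of these coefficients are nonzero, because any countably many points $x$ lie in one $C$. Let $m$ be the sum of the corresponding pairs.

*Suppose $\tau=\omega$.* We first show that there is $C_0\in\Gamma$ such that, for every $C\supseteq C_0$, the element $m_C$ agrees with a member of $k[I]$ on $\mathcal B(C)\setminus\mathcal B(C_0)$.

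Otherwise there is an increasing sequence $(C^\xi)_{\xi<\omega_1}$ in $\Gamma$ in which each $C^{\xi+1}$ witnesses the failure for $C^\xi$. Take $C\in\Gamma$ containing them all. Then $m_C$ is nonzero somewhere on each of the disjoint sets $\mathcal B(C^{\xi+1})\setminus\mathcal B(C^\xi)$. But $m_C$ is nonzero on only countably many balls, a contradiction.

Next choose $C_1\supseteq C_0$ such that $m_{C_0}$ vanishes on all balls missing $C_1$. Let $C\supseteq C_1$, and choose $n\in m_C+k[I]$ vanishing on $\mathcal B(C)\setminus\mathcal B(C_0)$. Consider an exit $t$ of $C_0$.

- If $t$ meets $C$, then its sub-balls at the next level lie in $\mathcal B(C)\setminus\mathcal B(C_0)$. So $n(t)=0$.
- If $t$ misses $C$, then it is also an exit of $C$, and $m_{C_0}(t)=0$. Since $n\sim_{C_0}m_{C_0}$, only finitely many such $t$ have $n(t)\ne0$.

Cancel these finitely many values by subtracting from $n$ elements of $k[I]$ supported in the exits concerned. This does not affect the values on $\mathcal B(C)\setminus\mathcal B(C_0)$. Now $n$ vanishes on every ball in $\mathcal B(C)$ that misses $C_0$.

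Define $n_C(t)=n(t)$ if $t$ meets $C_0$, and $n_C(t)=0$ otherwise. Since $n$ vanishes on the exits of $C_0$, this family is additive. So $n_C\in M_Z$, and $n_C\sim_Cm_C$.

By (U) for $C_0$, we have $n_C-n_{C_1}\in k[I]$. Hence $m=n_{C_1}$ satisfies $m\sim_Cm_C$ for all $C\supseteq C_1$, and therefore for all $C\in\Gamma$.

#### Conclusion.

For each small partition $Z$, the good sections over $F_Z$ form a coset of $k[I]$. The restriction maps between these cosets commute with the free action of $k[I]$, so they are bijections.

Fix a good section for the trivial partition. Its unique good extensions to the modules $F_Z$ are compatible, and their union is a section over $E^I$. This completes the induction and proves Theorem 5.2. ∎
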